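\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Amenability and Uniqueness in Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

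\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}

Voiculescu's noncommutative Weyl--von Neumann theorem \cite{Voi} and Connes' theorem on injective factors \cite{Connes} are the sources of two kinds of uniqueness results for maps into von Neumann algebras. The first gives approximation in the operator norm, but concerns only the codomain $\mathbb{B}(\h)$. The second applies to much more general codomains, but gives approximation only in a weak topology. In this paper we show that the stronger conclusion holds in the more general setting.

Unless stated otherwise, C*-algebras (other than ideals) and *-homomorphisms are unital. In the form given to it by Hadwin, Voiculescu's theorem reads as follows.

\begin{thm}[\cite{Voi}, \cite{Hadwin}]\label{thm:VH}
Two representations $\phi,\psi$ of a C*-algebra $\A$ on a Hilbert space $\h$ are approximately unitarily equivalent in norm exactly when $\phi(a)$ and $\psi(a)$ have equal rank for each $a\in\A$.
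\end{thm}

We shall compare the following relations.

\begin{df}
Let $\phi,\psi$ be *-homomorphisms from a C*-algebra $\A$ into a von Neumann algebra $\Mul$.
\begin{enumerate}
\item[(a)] They are \emph{norm} (resp.\ \emph{weak*}) \emph{approximately unitarily equivalent} if each is a pointwise limit of unitary conjugates of the other, in the norm (resp.\ weak*) topology.
\item[(b)] They are \emph{asymptotically unitarily equivalent} if there is a norm continuous path $(w_t)_{t\geq0}$ of unitaries in $\Mul$ with
\[
\lim_{t\to\infty}\|w_t\phi(a)w_t^*-\psi(a)\|=0\qquad(a\in\A).
\]
The equivalence is \emph{modulo} a closed ideal $\J$ of $\Mul$ if, in addition, $w_t\phi(a)w_t^*-\psi(a)\in\J$ for all $t$ and $a$.
\item[(c)] They have the \emph{same W*-rank} if $\phi(a)$ and $\psi(a)$ have Murray--von Neumann equivalent supports for every $a\in\A_+$.
\end{enumerate}
\end{df}

Ciuperca, Giordano, Ng and Niu \cite[Theorem 1.2]{CGNN} showed that equality of W*-ranks implies weak* approximate unitary equivalence when $\A$ is nuclear or $\Mul$ is semidiscrete. Ding and Hadwin \cite{DH} had asked when it implies equivalence in norm, and had proved that it does for AH domains. Norm results have since been obtained for full maps from nuclear algebras into properly infinite codomains (\cite{GN}, \cite{LSS}; see also \cite{HMS}), and for AH and ASH domains with finite or type $\mathrm{II}_\infty$ codomains (\cite{SS}, \cite{LHL}). The closest result to ours is due to Hua and White \cite{HW}. They use $KK$-theory to treat faithful nuclear maps into a $\mathrm{II}_1$ factor, when the domain is separable, exact and satisfies the universal coefficient theorem (UCT). They also derive the case of nuclear maps from exact algebras into type III factors from Kirchberg's work, and they leave the general $\mathrm{II}_\infty$ case open.

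Our main result gives the norm conclusion in the full generality of \cite{CGNN}, and somewhat beyond.

\begin{thm}\label{thm:rank}
Let $\phi,\psi$ be *-homomorphisms from a C*-algebra $\A$ into a von Neumann algebra $\Mul$. Assume one of the following: $\A$ is nuclear; $\Mul$ is semidiscrete; $\A$ is exact and $\phi,\psi$ are weakly nuclear.

Then $\phi$ and $\psi$ are norm approximately unitarily equivalent if and only if they have the same W*-rank.

In that case, if $\A$ is separable, they are asymptotically unitarily equivalent. If also $\Mul$ is countably decomposable, they are so modulo any weak* dense closed ideal of $\Mul$.
\end{thm}

Thus the UCT is not needed, and the codomain may have any type and any centre. When $\Mul$ is semidiscrete the domain is arbitrary, and the case $\Mul=\mathbb{B}(\h)$ is Theorem \ref{thm:VH}. (We do not recover the further results of \cite{HW} on maps into norm ultraproducts.)

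The reason behind Theorem \ref{thm:rank} is that the passage from the weak* topology to the norm requires no amenability at all.

\begin{thm}\label{thm:upgrade}
Let $\A$ be any C*-algebra and let $\Mul$ be a direct product of countably decomposable von Neumann algebras. Then weak* approximately unitarily equivalent *-homomorphisms $\phi,\psi:\A\to\Mul$ are norm approximately unitarily equivalent.

If $\A$ is separable, they are asymptotically unitarily equivalent. If also $\Mul$ is countably decomposable, they are so modulo any weak* dense closed ideal of $\Mul$.
\end{thm}

Sherman \cite{Sherman} proved the first assertion for a single normal operator, and showed that even then it fails for every other von Neumann algebra. So the hypothesis on $\Mul$ is optimal. The last assertion applies to the Breuer ideal of a $\mathrm{II}_\infty$ factor, and answers the question in the introduction of \cite{LHL}, whether approximate equivalence implies approximate equivalence modulo that ideal.

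Theorem \ref{thm:upgrade} also has consequences for the C*-algebraic structure of factors. A C*-algebra is \emph{separably $\D$-stable} if each of its separable subalgebras lies in a separable subalgebra $\B$ with $\B\cong\B\otimes\D$. Let $\Z$ be the Jiang--Su algebra. Whether the hyperfinite $\mathrm{II}_1$ factor $\R$ is separably $\Z$-stable is recorded as open in \cite{HW}; see \cite[Problem XCIV]{STW}.

\begin{thm}\label{thm:mcduff}
A $\mathrm{II}_1$ factor $\Mul$ with separable predual is separably $\Z$-stable if and only if $\Mul\cong\Mul\vt\R$. In particular, $\R$ is separably $\Z$-stable.
\end{thm}

Finally, the two characterizations of amenability in \cite{CGNN} hold in norm. Say that \emph{norm uniqueness holds} for $(\A,\Mul)$ if any two *-homomorphisms $\A\to\Mul$ with the same W*-rank are norm approximately unitarily equivalent.

\begin{thm}\label{thm:char}
{\rm (a)} A properly infinite von Neumann algebra $\Mul$ is semidiscrete if and only if norm uniqueness holds for $(\A,\Mul)$ for every C*-algebra $\A$.

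{\rm (b)} A C*-algebra $\A$ is nuclear if and only if norm uniqueness holds for $(\A,\Mul)$ for every von Neumann algebra $\Mul$.
\end{thm}

Theorem \ref{thm:upgrade} is proved in Section 2. We show that a unitary which almost commutes with $\phi(\A)$ on one vector can be replaced, on that vector, by a unitary which almost commutes with $\phi(\A)$ in norm. We then apply this alternately to $\phi$ and $\psi$. This scheme is modelled on the proof of homogeneity of the pure state space in \cite{FKK} and \cite{KOS}. In the tracial case the replacement step is close to the lifting of central sequences due to Sato \cite{Sato} and Kirchberg and R{\o}rdam \cite{KR}.

Sections 3 and 4 deduce Theorem \ref{thm:rank}. We prove the required weak* statement rather than quote it, because we need it for weakly nuclear maps (see also Remark \ref{rem:source}). There we follow the plan of \cite{CGNN}: split along the Breuer ideal in a factor, and then use reduction theory. Sections 5 to 7 contain the proofs of Theorems \ref{thm:mcduff} and \ref{thm:char}.

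\bigskip
\noindent{\bf Notations:} Let $\Mul$ be a von Neumann algebra with unitary group $U(\Mul)$.

\noindent
- $\Hom(\A,\Mul)$ is the set of *-homomorphisms, with the topology of pointwise weak* convergence. This is also the topology of pointwise strong* convergence, since the two topologies agree on $U(\Mul)$ and $\A$ is spanned by its unitaries. We put $(u\cdot\phi)(a)=u\phi(a)u^*$. Weak* approximate unitary equivalence means that the orbits $U(\Mul)\cdot\phi$ and $U(\Mul)\cdot\psi$ have the same closure.

\noindent
- A countably decomposable $\Mul$ is represented with a cyclic and separating unit vector $\xi$. The strong topology on bounded sets is then given by $x\mapsto\|x\xi\|$, and the topology of $U(\Mul)$ by the complete metric
\[
d(u,v)=\|(u-v)\xi\|+\|(u^*-v^*)\xi\|.
\]

\noindent
- A map $\psi\in\Hom(\A,\Mul)$ is \emph{weakly nuclear} if it is a pointwise weak* limit of maps $\beta\alpha$, where $\alpha:\A\to\M_k$ and $\beta:\M_k\to\Mul$ are unital completely positive (u.c.p.). Contractions converging weakly to a unitary converge strongly, so the convergence is pointwise strong. Hence a sequence suffices if $\A$ is separable and $\Mul$ is countably decomposable. $\Mul$ is \emph{semidiscrete} if its identity map is weakly nuclear. This is equivalent to injectivity (\cite{Connes}, \cite[Chapter 9]{BO}).

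\section{From weak* uniqueness to norm uniqueness}

We begin with two approximation lemmas of a standard kind.

\begin{lem}\label{lem:unitary}
Let $\N\subset\mathbb{B}(\h)$ be a von Neumann algebra, $c\in\N$ a contraction and $\eta\in\h$. Put $\delta=(\|\eta\|^2-\|c\eta\|^2)^{1/2}$. For every $\epsilon>0$ there is $u\in U(\N)$ with $\|u\eta-c\eta\|<2\delta+\epsilon$.
\end{lem}

\begin{proof}
Let $c=v|c|$ be the polar decomposition and $p=v^*v$. As $(1-|c|)^2\leq1-|c|^2$, we have $\|(1-p)\eta\|\leq\|(1-|c|)\eta\|\leq\delta$. For a unitary $u$,
\[
u\eta-c\eta=u(1-p)\eta+(up-v)\eta+v(1-|c|)\eta.
\]
So it suffices to find unitaries $u_n$ with $u_np\to v$ strongly.

After cutting by a central projection, $p$ is finite or properly infinite. If $p$ is finite, $v$ extends to a unitary. Otherwise write $p=\sum_{j\geq1}p_j$ with $p_j\sim p$, and put $r_n=p_1+\dots+p_n$. Since $p-r_n\sim p$, both $1-r_n$ and $1-vr_nv^*$ are equivalent to $1$. Hence there is a unitary $u_n$ with $u_nr_n=vr_n$, and $u_np-v=(u_n-v)(p-r_n)\to0$ strongly.
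\end{proof}

The next proof is the convexity argument used to construct quasicentral approximate units (\cite{Arveson}, \cite{AP}).

\begin{lem}\label{lem:kaplansky}
Let $\sigma$ be a representation of a C*-algebra $\B$, let $S\subset\B$ be finite, and let $k\in\sigma(\B)''\cap\sigma(S)'$ be self-adjoint. For every strong neighbourhood $\Omega$ of $k$ and every $\epsilon>0$, there is a self-adjoint $h\in\B$ with
\[
\|h\|\leq\|k\|,\qquad\sigma(h)\in\Omega,\qquad\|[h,s]\|<\epsilon\quad(s\in S).
\]
\end{lem}

\begin{proof}
We may take $\Omega$ convex. Then the set $C$ of self-adjoint $h\in\B$ satisfying the first two conditions is convex.

The normal extension of $\sigma$ maps $z\B^{**}$ isomorphically onto $\sigma(\B)''$ for some central projection $z$. The preimage $\tilde k\in z\B^{**}$ of $k$ commutes with $S$. By Kaplansky's theorem there is a net $(h_\lambda)$ in $C$ converging $\sigma$-strongly to $\tilde k$ in $\B^{**}$. Then $[h_\lambda,s]\to0$ weakly in $\B$ for $s\in S$. Thus $0$ lies in the weak closure of the convex set $\{([h,s])_{s\in S}:h\in C\}\subset\B^S$, and therefore in its norm closure.
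\end{proof}

For the next three statements, $\A$ is separable and $\J$ is a weak* dense closed ideal of $\Mul$. The case $\J=\Mul$ is allowed.

\begin{prop}\label{prop:local}
Let $\Mul\subset\mathbb{B}(\h)$, $\eta\in\h$ and $\phi\in\Hom(\A,\Mul)$. Given a finite set $\F\subset\A$ and $\epsilon>0$, there are a finite set $\G\subset\A$ and $\delta>0$ with the following property. If $u\in U(\Mul)$ and
\[
\|[u,\phi(a)]\eta\|<\delta\qquad(a\in\G),
\]
then there is a self-adjoint $h\in\J$ with
\begin{equation}\label{eq:local}
\|h\|\leq\pi,\qquad\|e^{ih}\eta-u\eta\|<\epsilon,\qquad\|[h,\phi(a)]\|<\epsilon\quad(a\in\F).
\end{equation}
\end{prop}

\begin{proof}
It is enough to find $h$ in $\Mul$. Indeed, an approximate unit $(e_\lambda)$ of $\J$ which is quasicentral for $\Mul$ converges strongly to $1$, and the exponential is strongly continuous on bounded sets. So if $h$ satisfies \eqref{eq:local}, then so does $e_\lambda he_\lambda$ for large $\lambda$.

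Suppose that no $\G$ and $\delta$ work for $\J=\Mul$. Since $\A$ is separable, there are unitaries $u_n$ with $\|[u_n,\phi(a)]\eta\|\to0$ for all $a\in\A$, none of which admits an $h$ as in \eqref{eq:local}.

Fix a free ultrafilter $\omega$. Let $\sigma$ be the natural representation of $\B=\ell^\infty(\mathbb{N},\Mul)$ on the Hilbert space ultrapower $\h_\omega$ (compare \cite{Raynaud}). Let $\tilde\eta\in\h_\omega$ be the class of the constant sequence $\eta$, and put
\[
U=\sigma((u_n)_n),\qquad\theta(a)=\sigma((\phi(a))_n),\qquad\N=\sigma(\B)''\cap\theta(\A)'.
\]
By the choice of the $u_n$, we have $U\theta(a)\tilde\eta=\theta(a)U\tilde\eta$ for all $a\in\A$.

Let $p$ be the projection onto the closed span of $\sigma(\B)'\theta(\A)\tilde\eta$. This subspace contains $\tilde\eta$ and is invariant under $\sigma(\B)'$ and $\theta(\A)$, so $p\in\N$. For $y\in\sigma(\B)'$ and $a,b\in\A$,
\[
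U\theta(a)\,y\theta(b)\tilde\eta=y\theta(ab)U\tilde\eta=\theta(a)U\,y\theta(b)\tilde\eta.
\]
Hence $[U,\theta(a)]p=0$, and so $Up\in\N$. As $Up\tilde\eta=U\tilde\eta$ has the same norm as $\tilde\eta$, Lemma \ref{lem:unitary} gives $W\in U(\N)$ with $\|W\tilde\eta-U\tilde\eta\|<\epsilon$.

Since $\N$ is a von Neumann algebra, $W=e^{ik}$ with $k=k^*\in\N$ and $\|k\|\leq\pi$. Apply Lemma \ref{lem:kaplansky} to $k$ and the constant sequences $\phi(a)$, $a\in\F$. We get self-adjoint elements $h_n\in\Mul$ of norm at most $\pi$ with
\[
\sup_n\|[h_n,\phi(a)]\|<\epsilon\quad(a\in\F),\qquad
\lim_{n\to\omega}\|e^{ih_n}\eta-u_n\eta\|<\epsilon.
\]
So some pair $(u_n,h_n)$ satisfies \eqref{eq:local}, a contradiction.
\end{proof}

\begin{cor}\label{cor:local}
Let $\Mul$ be countably decomposable, $\phi\in\Hom(\A,\Mul)$ and $u_0\in U(\Mul)$. Let $\F\subset\A$ be finite, $\epsilon>0$, and let $\Omega$ be a neighbourhood of $u_0$ in $U(\Mul)$.

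Then $u_0\cdot\phi$ has an open neighbourhood $\mathcal{U}$ in $\Hom(\A,\Mul)$ such that, for every unitary $u$ with $u\cdot\phi\in\mathcal{U}$, there is a self-adjoint $h\in\J$ with
\[
\|h\|\leq\pi,\qquad ue^{ih}\in\Omega,\qquad\|[h,\phi(a)]\|<\epsilon\quad(a\in\F).
\]
\end{cor}

\begin{proof}
The vector $\eta=u_0^*\xi$ is separating. Decreasing $\epsilon$, we may assume that $\Omega$ contains every unitary $w$ with $\|(w-u_0)\eta\|<\epsilon$. Take $\G$ and $\delta$ from Proposition \ref{prop:local}, and let $\mathcal{U}$ consist of those $\theta$ with $\|(\theta(a)-(u_0\cdot\phi)(a))\xi\|<\delta$ for $a\in\G$.

If $u\cdot\phi\in\mathcal{U}$, then
\[
\|[u^*u_0,\phi(a)]\eta\|=\|((u_0\cdot\phi)(a)-(u\cdot\phi)(a))\xi\|<\delta\qquad(a\in\G).
\]
The proposition, applied to $u^*u_0$, gives $h$. Finally,
\[
\|(ue^{ih}-u_0)\eta\|=\|e^{ih}\eta-u^*u_0\eta\|<\epsilon.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:path}
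Let $\Mul$ be countably decomposable, and let $\phi,\psi:\A\to\Mul$ be weak* approximately unitarily equivalent. Let $\F_1\subset\F_2\subset\cdots$ be finite subsets of $\A$ with dense union.

Then there are unitaries $(w_t)_{t\geq0}$ in $\Mul$ such that
\begin{enumerate}
\item $\|w_t-w_{t'}\|\leq2\pi|t-t'|$ for all $t,t'\geq0$;
\item $w_t\phi(a)w_t^*-\psi(a)\in\J$ for all $t\geq0$ and $a\in\A$;
\item $\|w_t\phi(a)w_t^*-\psi(a)\|\leq2^{2-n}$ for $a\in\F_n$ and $t\geq n-1$.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct unitaries $u_n,v_n$ and self-adjoint elements $h_n,k_n\in\J$ of norm at most $\pi$, for $n\geq1$. Writing $g_0=f_0=1$, $g_n=e^{ih_n}g_{n-1}$ and $f_n=e^{ik_n}f_{n-1}$, we require that, for $a\in\F_n$,
\begin{gather}
\|[h_n,\phi(a)]\|<2^{-n},\qquad\|[k_n,\psi(a)]\|<2^{-n},\label{eq:comm}\\
d(u_{n+1}g_n,u_ng_{n-1})<2^{-n},\qquad d(v_{n+1}f_n,v_nf_{n-1})<2^{-n},\label{eq:cauchy}\\
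\|((u_n\cdot\phi)(a)-(v_n\cdot\psi)(a))\xi\|<2^{-n}.\label{eq:close}
\end{gather}
The hypothesis says that an open set which meets one of the two orbits meets the other. Start with $u_1=1$ and $\mathcal{V}_0=\Hom(\A,\Mul)$. At the beginning of stage $n$ we have $u_n$, $g_{n-1}$ and an open set $\mathcal{V}_{n-1}$ containing $u_n\cdot\phi$. The stage has four steps.
\begin{enumerate}
\item[(i)] Apply Corollary \ref{cor:local} to $\phi$, $u_n$, $\F_n$, $2^{-n}$ and
\[
\Omega=\{w:d(wg_{n-1},u_ng_{n-1})<2^{-n}\}.
\]
This gives an open neighbourhood $\mathcal{U}_n$ of $u_n\cdot\phi$. Shrink it so that $\|((u_n\cdot\phi)(a)-\theta(a))\xi\|<2^{-n}$ for $\theta\in\mathcal{U}_n$ and $a\in\F_n$.
\item[(ii)] The open set $\mathcal{U}_n\cap\mathcal{V}_{n-1}$ contains $u_n\cdot\phi$, so it contains $v_n\cdot\psi$ for some unitary $v_n$. If $n\geq2$, the defining property of $\mathcal{V}_{n-1}$, applied to $v_n$, provides $k_{n-1}$. So $f_{n-1}$ is now defined.
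\item[(iii)] Apply Corollary \ref{cor:local} to $\psi$, $v_n$, $\F_n$, $2^{-n}$ and
\[
\Omega=\{w:d(wf_{n-1},v_nf_{n-1})<2^{-n}\}.
\]
This gives an open neighbourhood $\mathcal{V}_n$ of $v_n\cdot\psi$.
\item[(iv)] The open set $\mathcal{U}_n\cap\mathcal{V}_n$ contains $v_n\cdot\psi$, so it contains $u_{n+1}\cdot\phi$ for some unitary $u_{n+1}$. The defining property of $\mathcal{U}_n$, applied to $u_{n+1}$, provides $h_n$.
\end{enumerate}
These choices give \eqref{eq:comm}--\eqref{eq:close}. By \eqref{eq:cauchy}, the sequences $x_n=u_ng_{n-1}$ and $y_n=v_nf_{n-1}$ converge strong* to unitaries $x$ and $y$.

For $t\in[n-1,n]$ put
\[
r_t=g_{n-1}^*e^{-i(t-n+1)h_n},\qquad s_t=f_{n-1}^*e^{-i(t-n+1)k_n}.
\]
These are $\pi$-Lipschitz paths of unitaries in $1+\J$, with $r_n=g_n^*$ and $s_n=f_n^*$. For $t\in[n-1,n]$ we have
\[
\|(r_t\cdot\phi)(a)-(r_n\cdot\phi)(a)\|\leq\|[h_n,\phi(a)]\|,
\]
and likewise for $\psi$. By \eqref{eq:comm}, therefore, $r_t\cdot\phi$ and $s_t\cdot\psi$ converge pointwise in norm to *-homomorphisms $\phi'$ and $\psi'$. Moreover, for $a\in\F_n$ and $t\geq n-1$,
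\begin{equation}\label{eq:rate}
\|(r_t\cdot\phi)(a)-\phi'(a)\|\leq2^{1-n},\qquad
\|(s_t\cdot\psi)(a)-\psi'(a)\|\leq2^{1-n}.
\end{equation}
Since $\J$ is closed, $\phi'-\phi$ and $\psi'-\psi$ take values in $\J$.

Now $u_n\cdot\phi=x_n\cdot(r_{n-1}\cdot\phi)\to x\cdot\phi'$ pointwise strongly, and in the same way $v_n\cdot\psi\to y\cdot\psi'$. As $\xi$ is separating, \eqref{eq:close} shows that $x\cdot\phi'=y\cdot\psi'$.

Put $w_t=s_t^*y^*xr_t$. Then (1) is clear. Since $(y^*x)\cdot\phi'=\psi'$, we obtain (3) from \eqref{eq:rate}, and (2) by computing modulo $\J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upgrade}]
The last assertion is Theorem \ref{thm:path}. Let $\A$ be separable and $\Mul=\prod_i\Mul_i$, with each $\Mul_i$ countably decomposable. Apply Theorem \ref{thm:path} in each $\Mul_i$, with the same sets $\F_n$. The estimates (1) and (3) do not depend on $i$, so the direct sum of the paths is an asymptotic unitary equivalence. For general $\A$, apply this to the subalgebra generated by a given finite set.
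\end{proof}

\begin{cor}
In a direct product of countably decomposable von Neumann algebras, two $n$-tuples have the same strong* closed unitary orbit if and only if they have the same norm closed unitary orbit. In a finite von Neumann algebra, the norm closure and the strong closure of the unitary orbit of any $n$-tuple coincide.
\end{cor}

\begin{proof}
For the first assertion, rescale and apply Theorem \ref{thm:upgrade} to the universal C*-algebra generated by $n$ contractions. A finite algebra is a direct product of countably decomposable ones. On its bounded sets the strong and strong* topologies are both given by the $2$-norms of the normal traces, which are unitarily invariant. So any point in the strong closure of an orbit has the same strong* closed orbit, and the first assertion applies.
\end{proof}

\section{Norm uniqueness for von Neumann factor codomains}

We first record some elementary facts about W*-rank.

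\begin{lem}\label{lem:rank}
Let $\Mul$ be any von Neumann algebra and $\phi,\psi\in\Hom(\A,\Mul)$. Each of the following conditions implies that $\phi$ and $\psi$ have the same W*-rank.
\begin{enumerate}
\item[(a)] $\phi$ and $\psi$ are norm approximately unitarily equivalent.
\item[(b)] $\supp\phi((a-r)_+)\sim\supp\psi((a-r)_+)$ for all rational $r>0$ and all $a$ in a dense subset of $\A_+$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two observations. First, if $b,c\in\Mul_+$ and $\|b-c\|<r$, then $\supp(b-r)_+\wedge(1-\supp c)=0$, so $\supp(b-r)_+\precsim\supp c$.

Second, if a sequence of projections $p_n\precsim q$ increases to $p$, then $p\precsim q$. To see this we may take $q$ finite or properly infinite. In the first case, by cancellation, a partial isometry from $p_n$ into $q$ extends to one from $p_{n+1}$ into $q$, and we pass to the limit. In the second, we embed the successive differences of the $p_n$ in orthogonal copies of $q$ under $q$.

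By the second observation and symmetry, it suffices to show that $\supp\phi((b-2r)_+)\precsim\supp\psi(b)$ for $b\in\A_+$ and rational $r>0$. Under (a), this is immediate from the first observation. Under (b), choose $a$ in the dense set with $\|a-b\|<r$. Then
\[
\supp\phi((b-2r)_+)\precsim\supp\phi((a-r)_+)\sim\supp\psi((a-r)_+)\precsim\supp\psi(b).\qedhere
\]
\end{proof}

Nuclear C*-algebras are exact, and all their *-homomorphisms are weakly nuclear. So the hypothesis of Theorem \ref{thm:rank} amounts to:
\begin{enumerate}
\item[(H)] $\Mul$ is semidiscrete, or $\A$ is exact and $\phi,\psi$ are weakly nuclear.
\end{enumerate}

For the rest of this section, $\A$ is separable, $\Mul$ is a factor with separable predual, and $\phi,\psi$ have the same W*-rank and satisfy (H). Let $\K$ be the Breuer ideal, that is, the closed ideal generated by the finite projections. Thus $\K=\Mul$ if $\Mul$ is finite, and $\K=0$ in type III. A positive element $b$ lies in $\K$ exactly when $\supp(b-r)_+$ is finite for all $r>0$. Hence
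\[
\I:=\phi^{-1}(\K)=\psi^{-1}(\K).
\]
Let $P$ and $Q$ be the units of the weak* closures of $\phi(\I)$ and $\psi(\I)$. They are central in $\phi(\A)''$ and $\psi(\A)''$, respectively. We treat the summands $Q\psi$ and $(1-Q)\psi$ in turn.

\begin{lem}\label{lem:tracial}
The map $Q\psi$ is a pointwise weak* limit of maps $v^*\phi(\cdot)v$, where $v\in\K$ is a partial isometry with $v=vQ$.
\end{lem}

\begin{proof}
We may assume $Q\neq0$. Then $\Mul$ has a faithful normal semifinite trace $\tau$. The formula $\tau(b)=\int_0^\infty\tau(\supp(b-r)_+)\,dr$ shows that $\tau\phi=\tau\psi$ on $\A_+$. Let
\[
\I_0=\{c\in\A:\tau\psi(c^*c)<\infty\},
\]
an ideal contained in $\I$. Functional calculus on a strictly positive element of $\I$ gives an increasing sequence of positive contractions $e_n\in\I$ such that $\phi(e_n)\uparrow P$, $\psi(e_n)\uparrow Q$, and each $q_n=\supp\psi(e_n)$ has finite trace.

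Put $\N=Q\psi(\A)''$. It acts normally by left multiplication on the closure of $\psi(\I_0)$ in $L^2(\Mul,\tau)$, and the action is faithful since $\psi(e_n)\uparrow Q$. The same holds for $P\phi(\A)''$ and $\phi(\I_0)$. The map $\psi(c)\mapsto\phi(c)$ extends to a unitary between the two closures, which intertwines the actions of $\A$. We thus get an isomorphism $\kappa:\N\to P\phi(\A)''$ with
\[
\kappa(Q\psi(a))=P\phi(a),\qquad\tau(\phi(c)^*\kappa(x)\phi(c))=\tau(\psi(c)^*x\psi(c))
\]
for $a\in\A$, $c\in\I_0$ and $x\in\N_+$. Taking $c=e_n^{1/2}$ and letting $n\to\infty$, we see that $\kappa$ preserves $\tau$.

We claim that $\N$ is injective. Since $q_n\in\N$ and $q_n\uparrow Q$, the trace is semifinite on $\N$, so there is a normal conditional expectation $Q\Mul Q\to\N$. This proves the claim if $\Mul$ is injective. In the other case of (H), it shows that $Q\psi$ is weakly nuclear as a map into $\N$. Represent $\N$ on a Hilbert space $\h$. The product map $\A\odot\N'\to\mathbb{B}(\h)$ is then continuous for the minimal norm \cite[Theorem 3.8.5]{BO}. Extend it to a u.c.p.\ map on $\A\otimes_{\min}\mathbb{B}(\h)$. The restriction to $1\otimes\mathbb{B}(\h)$ is a conditional expectation onto $(Q\psi(\A))'=\N'$. So $\N'$ is injective, and hence so is $\N$.

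Fix $n$ and write $q=q_n$. By Connes' theorem (see \cite[Chapter XVI]{Tak}), $q\N q$ is generated by an increasing sequence of finite dimensional subalgebras $D_m$ containing $q$. Since $\kappa$ preserves the trace and $\Mul$ is a factor, comparison of matrix units gives $v_m\in\Mul$ with $v_m^*v_m=q$ and $v_mxv_m^*=\kappa(x)$ for $x\in D_m$. The maps $x\mapsto v_m^*\kappa(x)v_m$ on $q\N q$ are isometric for the $2$-norm and fix $D_m$. Therefore
\[
v_m^*\phi(a)v_m=v_m^*\kappa(q\psi(a)q)v_m\longrightarrow q\psi(a)q
\]
in $2$-norm, and hence weak*. Finally, $q_n\psi(a)q_n\to Q\psi(a)$ weak*.
\end{proof}

For the other summand we use two known results.
\begin{itemize}
\item If $\A$ is exact and $\I$ is a proper closed ideal, then every finite dimensional operator system in $\A/\I$ has a u.c.p.\ lift to $\A$ (Kirchberg and Effros--Haagerup; see \cite[Chapter 9]{BO}).
\item If $\B$ is unital, simple and purely infinite, then every nuclear u.c.p.\ map $\B\to\B$ is a pointwise norm limit of maps $b\mapsto s^*bs$, with $s\in\B$ an isometry (Kirchberg; see \cite[Proposition 1.7]{KP}).
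\end{itemize}

\begin{lem}\label{lem:essential}
Let $\F\subset\A$ be finite, let $\G$ be a finite set of normal states of $\Mul$, and let $\epsilon>0$. There is a sequence of contractions $y_j=y_j(1-Q)$ in $\Mul$ such that $ky_j\to0$ strongly for every $k\in\K$, and
\[
\limsup_j|\rho(y_j^*\phi(a)y_j-(1-Q)\psi(a))|\leq\epsilon\qquad(a\in\F,\ \rho\in\G).
\]
\end{lem}

\begin{proof}
We may assume $Q\neq1$, so that $\Mul$ is infinite. A positive element outside $\K$ dominates a positive multiple of an infinite projection, and all infinite projections are equivalent to $1$. Hence $\B=\Mul/\K$ is simple and purely infinite. Write $\dot x$ for the image of $x\in\Mul$ in $\B$. The induced map $\dot\phi$ identifies $\A/\I$ with a subalgebra of $\B$, and $(1-Q)\psi$ factors through $\A/\I$.

There are u.c.p.\ maps $\alpha:\B\to\M_m$ and $\beta:\M_m\to(1-Q)\Mul(1-Q)$ with
\begin{equation}\label{eq:factor}
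|\rho(\beta\alpha\dot\phi(a)-(1-Q)\psi(a))|<\epsilon/2\qquad(a\in\F,\ \rho\in\G).
\end{equation}
Indeed, by Arveson's extension theorem it suffices to define $\alpha$ on the operator system generated by $\dot\phi(\F)$. If $\Mul$ is semidiscrete, we use semidiscreteness of the corner. Otherwise, we lift this operator system to $\A$, apply an approximate factorization of $\psi$, and compress by $1-Q$.

Choose isometries $t_j\in\Mul$ with $\sum_{j\geq1}t_jt_j^*=1$. For a finite projection $e\neq0$ we have $\sum_j\tau(t_j^*et_j)=\tau(e)<\infty$, so $et_j\to0$ strongly. It follows that $kt_j\to0$ strongly for all $k\in\K$. Define a u.c.p.\ map $\gamma:\M_m\to\Mul$ by
\[
\gamma(b)=\sum_jt_j\big(\beta(b)+\operatorname{tr}(b)Q\big)t_j^*,
\]
where $\operatorname{tr}$ is the tracial state. Apply Kirchberg's result to $\dot\gamma\alpha:\B\to\B$, and lift the resulting isometry to a contraction $x\in\Mul$. We obtain $k_a\in\K$ with
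\[
\|x^*\phi(a)x-\gamma\alpha\dot\phi(a)-k_a\|<\epsilon/2\qquad(a\in\F).
\]
Put $y_j=xt_j(1-Q)$. Then $ky_j\to0$ strongly for $k\in\K$, and
\[
\|y_j^*\phi(a)y_j-\beta\alpha\dot\phi(a)-(1-Q)t_j^*k_at_j(1-Q)\|<\epsilon/2.
\]
The last term inside the norm tends to $0$ strongly, so \eqref{eq:factor} finishes the proof.
\end{proof}

\begin{prop}\label{prop:factor}
Under the assumptions of this section, $\phi$ and $\psi$ are weak*, and hence norm, approximately unitarily equivalent.
\end{prop}

\begin{proof}
Take $v$ and $(y_j)$ as in Lemmas \ref{lem:tracial} and \ref{lem:essential}, and put $c_j=v+(1-vv^*)y_j$. Then $c_j^*c_j\leq Q+(1-Q)=1$. Since $v\in\K$, both $vv^*y_j$ and $v^*\phi(a)y_j$ tend to $0$ strongly, for every $a\in\A$. Therefore
\[
c_j^*\phi(a)c_j-v^*\phi(a)v-y_j^*\phi(a)y_j\longrightarrow0\quad\text{weak*}.
\]
The two lemmas thus give a net of contractions $c_\lambda$ with $c_\lambda^*\phi(a)c_\lambda\to\psi(a)$ weak* for all $a$.

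Taking $a=1$ shows that $\|c_\lambda\xi\|\to1$. By Lemma \ref{lem:unitary}, after reindexing, there are unitaries $u_\lambda$ with $\|(u_\lambda-c_\lambda)\xi\|\to0$. So $u_\lambda-c_\lambda\to0$ strongly, and $u_\lambda^*\phi(a)u_\lambda\to\psi(a)$ weak*. Now exchange $\phi$ and $\psi$, and apply Theorem \ref{thm:upgrade}.
\end{proof}

\section{Norm uniqueness for general von Neumann algebra codomains}

Let $\A$ be separable and let $\phi,\psi$ have the same W*-rank. Fix a countable set $V\subset\Mul$ of partial isometries implementing the equivalences in Lemma \ref{lem:rank}(b), for a countable dense subset of $\A_+$. We use $V$ to carry the rank condition to fibres, subalgebras and corners.

\begin{prop}\label{prop:sigmafinite}
Let $\A$ be separable and $\Mul$ countably decomposable. If $\phi,\psi$ have the same W*-rank and satisfy {\rm (H)}, then they are weak* approximately unitarily equivalent.
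\end{prop}

\begin{proof}
We first reduce to a separable predual. Let $S\subset\Mul$ be a countable set containing $V$ and norm dense subsets of $\phi(\A)$ and $\psi(\A)$. In the weakly nuclear case of (H), choose sequences of approximate factorizations $\beta_n\alpha_n$ of $\phi$ and of $\psi$, and add to $S$ the images of the matrix units under the $\beta_n$. In the semidiscrete case, add instead the translates of $S$, at rational times, under the modular group of a faithful normal state. Then $S''$ is invariant under this group, so it is the range of a conditional expectation \cite[Theorem IX.4.2]{Tak}, and is injective.

In both cases $S''$ is countably generated and countably decomposable, so it has separable predual. As maps into $S''$, $\phi$ and $\psi$ satisfy (H), and they have the same W*-rank by Lemma \ref{lem:rank}. So we may assume $\Mul=S''$.

Let $\Mul=\int^\oplus_T\Mul_t\,d\mu(t)$ be the central decomposition, with $\mu$ a probability measure, and decompose $\phi$, $\psi$ and $\xi$ accordingly (see \cite[Part II]{Dix}). Decomposing the elements of $V$ and using Lemma \ref{lem:rank}, we see that $\phi_t$ and $\psi_t$ have the same W*-rank for almost every $t$.

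Condition (H) also holds almost everywhere. If $\Mul$ is injective, so is almost every $\Mul_t$ \cite[Proposition 6.5]{Connes}. In the other case, let $\beta_n\alpha_n\to\psi$ pointwise strongly. Each $\beta_n$ decomposes into u.c.p.\ maps $\beta_{n,t}$. A strongly convergent sequence of decomposable operators has a subsequence converging strongly in almost every fibre. By a diagonal argument over a countable dense subset of $\A$, a subsequence of $\beta_{n,t}\alpha_n$ converges to $\psi_t$ for almost every $t$. The same applies to $\phi$. So Proposition \ref{prop:factor} applies in almost every fibre.

Let $(b_m)$ be norm dense in the self-adjoint part of a separable weak* dense C*-subalgebra of $\Mul$, and put $w_m=e^{ib_m}$. By Kaplansky's theorem, $\{w_m(t)\}_m$ is strongly dense in $U(\Mul_t)$ for almost every $t$. Given a finite set $\F\subset\A$ and $\epsilon>0$, let $m(t)$ be the least $m$ such that
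\[
\|((w_m(t)\cdot\phi_t)(a)-\psi_t(a))\xi_t\|<\epsilon\qquad(a\in\F).
\]
This function is measurable and defined almost everywhere. Let $z_m$ be the central projection corresponding to $\{t:m(t)=m\}$. Then $u=\sum_mz_mw_m$ is a unitary with $\|((u\cdot\phi)(a)-\psi(a))\xi\|\leq\epsilon$ for $a\in\F$. By symmetry we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Necessity of the rank condition is Lemma \ref{lem:rank}(a). For sufficiency we may assume that $\A$ is separable, since (H) passes to subalgebras of $\A$. If $\Mul$ is countably decomposable, all the assertions follow from Proposition \ref{prop:sigmafinite} and Theorem \ref{thm:path}.

In general, let $\D\subset\Mul$ be the separable C*-algebra generated by $\phi(\A)$, $\psi(\A)$ and $V$. Let $\Gamma$ be a countable norm dense subgroup of its unitary group. Any nonzero projection $e\in\D'\cap\Mul$ dominates a nonzero countably decomposable projection $p\in\Mul$. The projection $\bigvee_{g\in\Gamma}gpg^*$ is then countably decomposable, lies under $e$, and commutes with $\D$. By Zorn's lemma, $1=\sum_ip_i$ for projections $p_i\in\D'\cap\Mul$ which are countably decomposable in $\Mul$.

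The maps $p_i\phi,p_i\psi:\A\to p_i\Mul p_i$ satisfy (H). They have the same W*-rank, by Lemma \ref{lem:rank} and the partial isometries in $p_iV$. Apply Proposition \ref{prop:sigmafinite} and Theorem \ref{thm:path} to each of these pairs, with the same sets $\F_n$. The direct sum of the resulting paths satisfies (1) and (3) of Theorem \ref{thm:path}, so it is an asymptotic unitary equivalence between $\phi$ and $\psi$.
\end{proof}

\begin{rem}\label{rem:source}
The statement of \cite[Theorem 1.2]{CGNN} needs two provisos. First, the maps must be unital: the maps $\mathbb{C}\to\mathbb{B}(\ell^2)$ sending $1$ to $1$ and to a proper infinite projection have the same W*-rank, but are not weak* approximately unitarily equivalent. For non-unital maps, one should compare the W*-ranks of their unital extensions to the algebra obtained by adjoining a new unit.

Second, weak* equivalence does not detect uncountable ranks. On a Hilbert space of dimension $\aleph_1$, projections of corank $\aleph_1$ and of ranks $\aleph_0$ and $\aleph_1$ define weak* approximately unitarily equivalent representations of $\mathbb{C}^2$. So for arbitrary $\Mul$, it is norm equivalence that W*-rank classifies.
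\end{rem}

\section{The McDuff property and norm uniqueness}

In this section it matters that Theorem \ref{thm:upgrade} allows arbitrary domains.

\begin{prop}\label{prop:central}
Let $\Mul$ be countably decomposable with $\Mul\cong\Mul\vt\R$. For every finite set $\F\subset\Mul$ and $\epsilon>0$, there is a normal embedding $\gamma:\R\to\Mul$ with
\[
\|[\gamma(b),a]\|\leq\epsilon\|b\|\qquad(a\in\F,\ b\in\R).
\]
\end{prop}

\begin{proof}
Write $\Mul=\Mul_0\vt\R$, and let $\R$ be generated by the increasing subalgebras $\M_{2^n}$. Fix an isomorphism $\theta_0:\R\to\R\vt\R$. We compare the isomorphism $\theta=\mathrm{id}\otimes\theta_0:\Mul\to\Mul\vt\R$ with the embedding $\iota(x)=x\otimes1$.

There are unitaries $u_n\in1\otimes(\R\vt\R)$ such that $u_n\cdot\theta=\iota$ on $\Mul_0\otimes\M_{2^n}$. Equip $\Mul$ and $\Mul\vt\R$ with the products of a fixed faithful normal state of $\Mul_0$ and the traces. The maps $\theta$, $\iota$, $u_n\cdot\theta$ and $u_n^*\cdot\iota$ preserve these states, so they are isometric for the associated $2$-norms. As $\bigcup_n\Mul_0\otimes\M_{2^n}$ is dense for the $2$-norm, we get $u_n\cdot\theta\to\iota$ and $u_n^*\cdot\iota\to\theta$ pointwise strongly.

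By Theorem \ref{thm:upgrade}, there is a unitary $w$ with $\|w\theta(a)w^*-a\otimes1\|\leq\epsilon/2$ for $a\in\F$. Put $\gamma(b)=\theta^{-1}(w^*(1\otimes b)w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mcduff}]
We use the fact that a separable unital C*-algebra $\B$ is $\Z$-stable if and only if there is a sequence of unital embeddings $\Z\to\B$ which is pointwise approximately central in norm \cite[Theorem 2.2]{TW}.

Suppose that $\Mul\cong\Mul\vt\R$, and fix a unital copy of $\Z$ in $\R$. Given a separable subalgebra $\B_1\subset\Mul$, define $\B_{n+1}=C^*(\B_n,\gamma_n(\Z))$ inductively. Here $\gamma_n$ comes from Proposition \ref{prop:central}, with $\epsilon=1/n$ and with $\F$ consisting of the first $n$ terms of fixed dense sequences in $\B_1,\dots,\B_n$. The closure of $\bigcup_n\B_n$ is then $\Z$-stable.

Conversely, suppose that $\Mul$ is separably $\Z$-stable. It then has a separable, unital, weak* dense, $\Z$-stable subalgebra. This gives a unital copy of the simple algebra $\Z$ in the relative commutant of $\Mul$ in its tracial ultrapower. So that relative commutant is noncommutative, and $\Mul\cong\Mul\vt\R$ by McDuff's theorem \cite{McDuff}.
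\end{proof}

\begin{rem}
The same proof works with $\Z$ replaced by any UHF algebra of infinite type. Also, by Proposition \ref{prop:central}, every element $x$ of a McDuff $\mathrm{II}_1$ factor is a norm limit of reducible operators $pxp+(1-p)x(1-p)$, with $p$ a projection of trace $1/2$. This disproves \cite[Conjecture 1.1]{HMS}, which predicts that the reducible operators are nowhere dense in every finite factor with separable predual.
\end{rem}

\section{Injectivity and norm uniqueness}

The converse implications in Theorem \ref{thm:char} are essentially in \cite{CGNN}. They rest on the idea, taken from there, of comparing a given map with a map into a type I subfactor.

\begin{lem}\label{lem:converse}
Let $\Mul$ be properly infinite, and suppose that norm uniqueness holds for $(\A,\Mul)$. Suppose also that some $\sigma\in\Hom(\A,\Mul)$ takes values in a type I subfactor and satisfies $\supp\sigma(a)\sim1$ for all nonzero $a\in\A_+$. Then every $\phi\in\Hom(\A,\Mul)$ is weakly nuclear.
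\end{lem}

\begin{proof}
Take isometries with $s_1s_1^*+s_2s_2^*=1$. The *-homomorphism $s_1\phi(\cdot)s_1^*+s_2\sigma(\cdot)s_2^*$ has the same W*-rank as $\sigma$. So $\phi$ is a pointwise norm limit of maps $s_1^*u\sigma(\cdot)u^*s_1$ with $u$ unitary. Type I factors are semidiscrete, so $\sigma$ is weakly nuclear, and hence so is $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}(a)]
One direction is Theorem \ref{thm:rank}. For the other, let $\A\subset\Mul$ be a separable C*-subalgebra. The algebra $\Mul$ contains $\mathbb{B}(\ell^2)$ as a subfactor. Let $\sigma$ be a faithful representation of $\A$ on $\ell^2$ of infinite multiplicity. By Lemma \ref{lem:converse}, the inclusion $\A\to\Mul$ is weakly nuclear. The maps $\A\to\M_k$ in its approximate factorizations extend to $\Mul$ by Arveson's theorem. As $\A$ was arbitrary, $\Mul$ is semidiscrete.
\end{proof}

\section{Nuclearity and norm uniqueness}

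\begin{proof}[Proof of Theorem \ref{thm:char}(b)]
Again one direction is Theorem \ref{thm:rank}. For the other, represent $\A$ faithfully on a Hilbert space $\h$, and choose an infinite set $X$ with $|X|\geq\dim\h$. Put
\[
\Mul=\A^{**}\vt\mathbb{B}(\h\otimes\ell^2(X)),\qquad
\phi(a)=a\otimes1,\qquad\sigma(a)=1\otimes(a\otimes1).
\]
For nonzero $a\in\A_+$, the operator $a\otimes1$ on $\h\otimes\ell^2(X)$ has rank $|X|$, so $\supp\sigma(a)\sim1$. By Lemma \ref{lem:converse}, $\phi$ is weakly nuclear. Composing with a normal slice map, we see that the inclusion $\A\to\A^{**}$ is weakly nuclear. This is equivalent to nuclearity of $\A$ \cite[Proposition 2.3.8]{BO}.
\end{proof}

\end{document}
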